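\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{trace}}
\newcommand{\Diag}{\operatorname{Diag}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\FRAC}{\operatorname{FRAC}}
\newcommand{\ol}{\overline}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cm}[thm]{Claim}
\newtheorem{ques}[thm]{Question}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lm*}{Lemma}

\title{The Integrality Gap of the Lov\'asz Theta Function Is $n/(\log n)^{\Theta(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Lov\'asz theta function $\vartheta$ is the basic semidefinite relaxation of the stable set and graph coloring problems. On graphs with $n$ vertices its integrality gap is $O(n/\log^2 n)$, and Feige showed in the 1990s that the gap is at least $n/2^{O(\sqrt{\log n})}$. We prove that the upper bound is correct up to one logarithmic factor: the gap is $\Omega(n/\log^3 n)$ for both problems. We also construct graphs with stability number less than $k$ and $\vartheta\geq n^{1-O(\sqrt{(\log k)/k})}/k$, where the previous exponent was $1-O(1/\log k)$. The same graphs give $D^{\Omega(\sqrt{k/\log k})}$ vectors in $\R^D$, for $D\geq k^2$, such that any $k$ of them include an orthogonal pair. The previous exponent, due to Alon and Szegedy, was $\Omega(\log k/\log\log k)$. Our graphs can be viewed as overlaying many of the \emph{simplicial instances} that Gutekunst and Williamson introduced for the traveling salesman problem.
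\end{abstract}

\section{Introduction}

This paper determines, up to a logarithmic factor, the worst-case quality of the standard semidefinite program (SDP) for the stable set problem. An input is a graph $G$ on $n$ vertices. A set of vertices is \emph{stable} if no two of them are adjacent, and the \emph{stability number} $\alpha(G)$ is the largest size of a stable set. The \emph{chromatic number} $\chi(G)$ is the least number of stable sets that cover the vertices. Both are NP-hard to compute. The best approximation ratio we know of for either is $O(n(\log\log n)^2/\log^3 n)$, due to Feige \cite{Fei04} for $\alpha$ and to Halld\'orsson \cite{Hal93} for $\chi$.

Lov\'asz \cite{Lov79} introduced an SDP whose value $\vartheta(G)$ satisfies
$$\alpha(G)\leq \vartheta(G)\leq \chi(\ol G),$$
where $\ol G$ is the complement of $G$. Thus $\vartheta$ relaxes both problems. Its \emph{integrality gaps} are the largest values of $\vartheta(G)/\alpha(G)$ and of $\chi(G)/\vartheta(\ol G)$ over graphs on $n$ vertices. Erd\H{o}s \cite{Erd67} showed that $\chi(\ol G)/\alpha(G)=O(n/\log^2 n)$ for every graph. Both gaps are therefore $O(n/\log^2 n)$, for a reason that has nothing to do with semidefinite programming.

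Random graphs give a gap of order $\sqrt n/\log n$ (Juh\'asz \cite{Juh82}). Feige \cite{Fei97} used randomized graph products to prove the much larger lower bound $n/2^{O(\sqrt{\log n})}$. To our knowledge this has remained the best lower bound, and it has been open whether $\vartheta$ always saves a factor that grows faster than every power of $\log n$. Feige, Langberg, and Schechtman \cite{FLS04} obtained a gap of $n/(\log n)^{O(1)}$ for the vector chromatic number of Karger, Motwani, and Sudan \cite{KMS98}. That relaxation is weaker than $\vartheta$: it has an inequality for each edge where $\vartheta$ has an equation, and their solutions do not satisfy the equations.

A similar distance separates the known bounds when the stability number is small. Alon and Kahale \cite{AK98} proved that $\alpha(G)<k$ implies $\vartheta(G)=O(n^{1-2/k})$, which is tight for $k=3$ by a construction of Alon \cite{Alo94}. For large $k$, Feige's method gives only $\vartheta(G)\geq n^{1-O(1/\log k)}$; see \cite{AK98, BLS20}. A related problem of Erd\H{o}s asks how many nonzero vectors $\R^D$ can contain if any $k$ of them include an orthogonal pair. Ramsey's theorem gives an upper bound of $D^{O(k)}$, and Alon and Szegedy \cite{AS99} gave a lower bound of $D^{\Omega(\log k/\log\log k)}$. Over prime fields, Haviv, Mattheus, Milojevi\'c, and Wigderson \cite{HMMW24} obtained the exponent $\Omega(k/\log k)$, but their result does not apply to real vectors.

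Our main result is that $\vartheta$ saves only a power of $\log n$. For every $n$ we find a graph with
$$\alpha(G)=O(\log^2 n), \qquad \vartheta(G)=\Omega(n/\log n), \qquad \vartheta(\ol G)=O(\log n).$$
These graphs give the following lower bounds on integrality gaps.
\begin{itemize}
\item The theta function has gap $\Omega(n/\log^3 n)$, both for the stable set problem and for coloring.
\item Schrijver's strengthening $\vartheta'$ \cite{Sch79} has gap $\Omega(n/\log^4 n)$.
\item The relaxation given by $r$ rounds of the semidefinite operator of Lov\'asz and Schrijver \cite{LS91} has gap at least $n/(C\log n)^{2r+2}$, for an absolute constant $C$.
\end{itemize}
Our second result is that in both problems of the previous paragraph the exponent depends polynomially on $k$: we replace $\log k$ and $\log k/\log\log k$ by $\sqrt{k/\log k}$. We do not determine the exact power of $\log n$ in the first result or the exact power of $k$ in the second.

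Our construction has a parallel in the work of Gutekunst and Williamson \cite{GW19} on SDP relaxations of the traveling salesman problem. Their \emph{simplicial instances} split the vertices into $g$ groups and put each group at a corner of a regular simplex. The cost matrix is then a Kronecker product of matrices built from $I$ and $J$. As a result, feasible SDP solutions can be written in closed form and diagonalized explicitly, and their gap grows with $g$. In these terms, we place many simplicial instances on one vertex set and join two vertices when their total distance equals one prescribed value. A feasible solution is then an affine function of the total distance. A similar diagonalization controls the stable sets of this graph, and letting $g$ grow again improves the bound.

Several ingredients come from earlier work. Graphs defined by one forbidden distance were studied by Frankl and R\"odl \cite{FR87}. Our count of edges inside large sets is a discrete counterpart of an estimate of Klartag and Regev \cite{KR11} for orthogonal pairs on the sphere, which they also derive from hypercontractivity. We pass from edge counts to stable sets by the method of Kleitman and Winston \cite{KW82}; see also Alon and R\"odl \cite{AR05}. Sampling a geometric graph is the approach of \cite{FLS04}, and sampling a graph product is that of \cite{BS92,Fei97,AS99}. Haviv et al.\ \cite{HMMW24} combined such sampling with a count of stable sets in their work on finite fields. The point of the present paper is that a graph defined by an \emph{exact} distance keeps its edge density on very small sets, so that these tools apply to $\vartheta$ itself.

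Section \ref{sec:sdp} fixes notation and defines the relaxations. Section \ref{sec:gap} constructs the graphs and proves the three gaps listed above. Section \ref{sec:bounded} treats bounded stability number and nearly orthogonal vectors. Section \ref{sec:conc} lists the questions that remain, and the Appendix proves two analytic lemmas.

\section{SDP Relaxations of the Stable Set Problem}\label{sec:sdp}

\subsection{Notation and Preliminaries}

Graphs are finite and simple, logarithms are natural, and $[n]=\{1,\dots,n\}$. We write $I$ and $J$ for the identity and all-ones matrices, with a subscript for the dimension when needed, and $\one_U$ for the indicator vector of a set $U$. The notation $M\succeq 0$ means that $M$ is symmetric and positive semidefinite. Both the Kronecker product $M\otimes M'$ and the entrywise product $M\circ M'$ of positive semidefinite matrices are positive semidefinite. We write $\sqrt{-1}$ for the imaginary unit. No attempt is made to optimize constants.

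Fix integers $g\geq 2$ and $d\geq 1$. Let $Q=[g]^d$ and $N=|Q|=g^d$. The matrices
$$\Pi_0=\tfrac1g J_g, \qquad \Pi_1=I_g-\tfrac1g J_g$$
are complementary orthogonal projections. For $0\leq j\leq d$, let $E_j$ be the sum of all products $\Pi_{b_1}\otimes\cdots\otimes\Pi_{b_d}$ with $b\in\{0,1\}^d$ and $\sum_i b_i=j$. Each $E_j$ is positive semidefinite, and for all complex $\lambda_0,\lambda_1$,
\begin{equation}\label{eq:kron}
(\lambda_0\Pi_0+\lambda_1\Pi_1)^{\otimes d}=\sum_{j=0}^d \lambda_0^{d-j}\lambda_1^j E_j.
\end{equation}
For a nonempty set $U\subseteq Q$, define
$$w_j(U)=\frac{N}{|U|^2}\,\one_U^TE_j\one_U .$$
These numbers are nonnegative. Since $E_0=J_N/N$ and $\sum_j E_j=I_N$, we have $w_0(U)=1$ and $\sum_j w_j(U)=N/|U|$.

We need two estimates, both proved in the Appendix. The first is a form of the hypercontractive inequality, which goes back to Bonami \cite{Bon70}; see Wolff \cite{Wol07} for sharp constants on general finite spaces.

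\begin{lm}\label{lm:hyper}
Let $g\geq 8$, let $U\subseteq Q$ be nonempty, and let $0\leq r\leq 1$. Then
$$\sum_{j=0}^d r^jw_j(U)\leq \left(\frac{N}{|U|}\right)^{2gr/\log g}.$$
\end{lm}

\begin{lm}\label{lm:binom}
Let $g\geq 8$ and $s\geq 2$ be integers. A binomial random variable with $gs^2$ trials and success probability $1/g$ equals $s^2-s$ with probability at least $1/(25s)$.
\end{lm}

\subsection{SDP Relaxations}

For a graph $G$ with vertex set $[n]$, the number $\vartheta(G)$ is the optimal value of
\begin{equation}\label{eq:theta}
\begin{array}{lll}
\max & \tr(JX) & \\
\text{subject to} & \tr(X)=1 & \\
 & X_{uv}=0 & uv\in E(G)\\
 & X\succeq 0. &
\end{array}
\end{equation}
Schrijver's bound $\vartheta'(G)$ is the optimal value when $X$ is also required to be entrywise nonnegative.

To define the Lov\'asz--Schrijver relaxations, let
$$\FRAC(G)=\{p\in[0,1]^n: p_u+p_v\leq 1 \text{ for } uv\in E(G)\}.$$
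For a convex set $K\subseteq[0,1]^n$, let $\widehat K=\{\lambda(1,p):\lambda\geq 0,\ p\in K\}$. A vector $p$ lies in $N_+(K)$ if there is a matrix $Y\succeq 0$, indexed by $\{0\}\cup[n]$, such that
\begin{itemize}
\item the diagonal of $Y$ and the column $Ye_0$ both equal $(1,p)$, and
\item $Ye_u\in\widehat K$ and $Y(e_0-e_u)\in\widehat K$ for every $u\in[n]$.
\end{itemize}
Here $e_0,\dots,e_n$ are the standard basis vectors. The relaxation with $r$ rounds maximizes $\sum_u p_u$ over $N_+^r(\FRAC(G))$.

All of our feasible solutions come from one kind of matrix. For $t\geq 1$, call a symmetric matrix $M$ indexed by the vertices of $G$ a \emph{$t$-representation} of $G$ if
$$M_{uu}=1 \text{ for all } u, \qquad M_{uv}=0 \text{ for all } uv\in E(G), \qquad tM-J\succeq 0.$$
This is the matrix form of a strict vector $t$-coloring \cite{KMS98}. Such an $M$ is positive semidefinite, so it is also a $t'$-representation for every $t'\geq t$.

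\begin{lm}\label{lm:rep}
If a graph $G$ on $n$ vertices has a $t$-representation, then $\vartheta(G)\geq n/t$ and $\vartheta(\ol G)\leq t$.
\end{lm}

\begin{proof}
The matrix $M/n$ is feasible for SDP (\ref{eq:theta}), and its value is at least $\tr(JJ)/(tn)=n/t$. Now let $X$ be feasible for the SDP of $\ol G$. For $u\neq v$, one of $X_{uv}$ and $M_{uv}$ is zero. Hence $\tr(JX)\leq t\,\tr(MX)=t\,\tr(X)=t$.
\end{proof}

We will first build a very large graph and then sample from it. For a graph $H$, let $P_k(H)$ be the probability that no two of $k$ independent, uniformly random vertices of $H$ are adjacent. Repeated vertices are allowed and count as nonadjacent.

\begin{lm}\label{lm:sample}
Let $k\geq 2$ and $n\geq 1$ be integers. Suppose that $H$ has a $t$-representation of rank at most $R$ and that $P_k(H)\leq n^{-k}$. Then some graph $G$ on $n$ vertices has $\alpha(G)<k$ and has a $t$-representation of rank at most $R$.
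\end{lm}

\begin{proof}
Let $M$ be the representation of $H$. Draw vertices $x_1,\dots,x_n$ of $H$ independently and uniformly, and join $u,v\in[n]$ when $x_u$ and $x_v$ are adjacent. The matrix $(M_{x_ux_v})_{u,v}$ is a $t$-representation of the resulting graph and has rank at most $R$. The expected number of stable sets of size $k$ is $\binom nk P_k(H)\leq 1/k!<1$, so some outcome has none.
\end{proof}

\section{An Integrality Gap of $\Omega(n/\log^3 n)$}\label{sec:gap}

The goal of this section is the following theorem.

\begin{thm}\label{thm:main}
For every $n\geq 3$ there is a graph $G$ on $n$ vertices that has $\alpha(G)=O(\log^2 n)$ and has a $t$-representation with $t=O(\log n)$.
\end{thm}

By Lemma \ref{lm:rep}, this graph has $\vartheta(G)=\Omega(n/\log n)$ and $\vartheta(\ol G)=O(\log n)$. It also has $\chi(G)\geq n/\alpha(G)=\Omega(n/\log^2 n)$. Together with the upper bound of Erd\H{o}s, we obtain:

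\begin{cor}\label{cor:gap}
The maxima of $\vartheta(G)/\alpha(G)$ and of $\chi(G)/\vartheta(\ol G)$ over graphs on $n$ vertices are both $\Omega(n/\log^3 n)$ and $O(n/\log^2 n)$.
\end{cor}

\subsection{Feasible Solutions from Simplicial Instances}

Let $g\geq 8$ and $s\geq 2$ be integers, and set $d=gs^2$. Theorem \ref{thm:main} needs only $g=8$, but Section \ref{sec:bounded} uses larger values.

Each coordinate $i\in[d]$ splits $Q=[g]^d$ into $g$ groups of equal size, according to the value of $x_i$. The simplicial instance with these groups has distance matrix
$$D_i=J_g\otimes\cdots\otimes J_g\otimes(J_g-I_g)\otimes J_g\otimes\cdots\otimes J_g,$$
with $J_g-I_g$ in position $i$. For $x,y\in Q$, let
$$a(x,y)=|\{i: x_i=y_i\}|=d-\sum_{i=1}^d (D_i)_{xy}$$
be the number of instances in which $x$ and $y$ share a group. For uniformly random $x$ and $y$ this is a binomial variable with mean $s^2$ and standard deviation about $s$. Define the graph $H=H(g,s)$ on $Q$ by
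$$xy\in E(H)\quad\Longleftrightarrow\quad a(x,y)=s^2-s.$$
There are no loops, since $a(x,x)=d$.

\begin{prop}\label{prop:feas}
The graph $H(g,s)$ has a $gs$-representation of rank at most $(gs)^2$.
\end{prop}

\begin{proof}
Let $t=(g-1)s+1\leq gs$, and define
$$M_{xy}=\frac{a(x,y)-s^2+s}{st}.$$
Then $M$ vanishes on edges, and its diagonal entries equal $(gs^2-s^2+s)/(st)=1$. Since $s^2=d/g$,
$$tM-J=\frac1s\sum_{i=1}^d\left(\left(1-\frac1g\right)J-D_i\right)=\frac1s\sum_{i=1}^d J_g\otimes\cdots\otimes\Pi_1\otimes\cdots\otimes J_g,$$
with $\Pi_1$ in position $i$. Each term of the last sum is positive semidefinite and has rank $g-1$. Hence $tM-J\succeq 0$, and $M$ has rank at most $d(g-1)+1\leq (gs)^2$.
\end{proof}

\subsection{Stable Sets}

It remains to show that random vertices of $H$ rarely form a stable set. Throughout this subsection, let
$$\mu=g^{-s/300}.$$
The key fact is that the edge density of $H$, which has order $1/s$, survives on every set that contains a $\mu$ fraction of the vertices.

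\begin{prop}\label{prop:dense}
Let $U\subseteq Q$ have $|U|\geq \mu N$, and let $x,y$ be independent and uniform in $U$. Then $x$ and $y$ are adjacent in $H$ with probability at least $1/(50s)$.
\end{prop}

We compare the characteristic function of $a(x,y)$ with that of the binomial distribution. For $\tau\in[-\pi,\pi]$, write
$$z=e^{\tau\sqrt{-1}},\qquad \beta_0=\frac{g-1+z}{g},\qquad \beta_1=\frac{z-1}{g}.$$
The binomial distribution with $d$ trials and success probability $1/g$ has characteristic function $\beta_0^d$.

\begin{cm}\label{cm:char}
$\E\, z^{a(x,y)}=\sum_{j=0}^d\beta_0^{d-j}\beta_1^j\,w_j(U).$
\end{cm}

\begin{proof}
The matrix $J_g+(z-1)I_g$ has diagonal entries $z$ and all other entries $1$. The $(x,y)$ entry of its $d$th Kronecker power is therefore $z^{a(x,y)}$. Since $J_g+(z-1)I_g=g(\beta_0\Pi_0+\beta_1\Pi_1)$, Equation (\ref{eq:kron}) gives
$$\E\, z^{a(x,y)}=\frac{1}{|U|^2}\one_U^T\left(N\sum_{j=0}^d\beta_0^{d-j}\beta_1^jE_j\right)\one_U,$$
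which is the claim.
\end{proof}

\begin{cm}\label{cm:close}
$\left|\E\, z^{a(x,y)}-\beta_0^d\right|\leq e^{-s^2\tau^2/6}\left(e^{s|\tau|/100}-1\right).$
\end{cm}

\begin{proof}
Let $r=|\beta_1|/|\beta_0|$. We have $|g-1+z|\geq g-2$ and $|z-1|\leq\min\{2,|\tau|\}$, so $r\leq 1$ and $r\leq|\tau|/(g-2)$. By Claim \ref{cm:char} and $w_0(U)=1$,
$$\left|\E\, z^{a(x,y)}-\beta_0^d\right|\leq|\beta_0|^d\left(\sum_{j=0}^d r^jw_j(U)-1\right).$$

We bound the two factors separately. Lemma \ref{lm:hyper} and $N/|U|\leq g^{s/300}$ give
$$\sum_{j=0}^d r^jw_j(U)\leq\exp\left(\frac{s}{300}\cdot 2gr\right)\leq\exp\left(\frac{s}{300}\cdot\frac{2g}{g-2}|\tau|\right)\leq e^{s|\tau|/100},$$
since $2g/(g-2)\leq 3$. Next, $|\beta_0|^2=1-2(g-1)(1-\cos\tau)/g^2$, and $1-\cos\tau\geq 2\tau^2/\pi^2$ on $[-\pi,\pi]$. Using $d=gs^2$ and $g\geq 8$,
$$|\beta_0|^d\leq\exp\left(-s^2\,\frac{g-1}{g}(1-\cos\tau)\right)\leq\exp\left(-\frac{7}{4\pi^2}s^2\tau^2\right)\leq e^{-s^2\tau^2/6}.\qedhere$$
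\end{proof}

\begin{proof}[Proof (of Proposition \ref{prop:dense})]
Let $b$ be the binomial probability in Lemma \ref{lm:binom}. By Fourier inversion,
$$\Pr[a(x,y)=s^2-s]-b=\frac{1}{2\pi}\int_{-\pi}^{\pi}\left(\E\, z^{a(x,y)}-\beta_0^d\right)z^{-(s^2-s)}\,d\tau.$$
Apply Claim \ref{cm:close} and substitute $u=s|\tau|$. The absolute value of the right-hand side is at most
\begin{align*}
\frac{1}{\pi s}\int_0^\infty e^{-u^2/6}\left(e^{u/100}-1\right)du
&\leq\frac{1}{100\pi s}\int_0^\infty u\,e^{-u^2/6+u/100}\,du\\
&\leq\frac{e^{0.0003}}{100\pi s}\int_0^\infty u\,e^{-u^2/12}\,du\\
&=\frac{6e^{0.0003}}{100\pi s}<\frac{1}{50s}.
\end{align*}
The first line uses $e^v-1\leq ve^v$, and the second uses $u/100\leq u^2/12+0.0003$. Since $b\geq 1/(25s)$, the proposition follows.
\end{proof}

We now turn this density bound into a bound on $P_k(H)$.

\begin{prop}\label{prop:Pk}
If $g\geq 8$, $s\geq 600$, and $k\geq s^2\log g$, then $P_k(H(g,s))\leq g^{-sk/1200}$.
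\end{prop}

We use the procedure of Kleitman and Winston \cite{KW82}. Fix an ordering of $Q$. Given any set $S\subseteq Q$, start with $U=Q$ and $F=\emptyset$, and repeat the following while $|U|>\mu N$.
\begin{enumerate}
\item Let $v$ be the first vertex of maximum degree in the subgraph of $H$ induced by $U$.
\item If $v\in S$, add $v$ to $F$ and delete $v$ and all of its neighbors from $U$. Otherwise delete only $v$ from $U$.
\end{enumerate}
Let $F(S)$ and $C(S)$ be the final values of $F$ and $U$. For every $S$ we have $F(S)\subseteq S$ and $|C(S)|\leq\mu N$. Set $\ell=\lceil (s^2\log g)/6\rceil$.

\begin{cm}\label{cm:KW}
If $S$ is stable and $F=F(S)$, then $|F|\leq\ell$ and $S\subseteq F\cup C(F)$.
\end{cm}

\begin{proof}
By Proposition \ref{prop:dense}, the vertex $v$ chosen in step 1 has at least $|U|/(50s)$ neighbors in $U$. After $j$ vertices have been added to $F$, we therefore have $|U|\leq e^{-j/(50s)}N$. This is at most $\mu N$ once $j\geq 50s\log(1/\mu)=(s^2\log g)/6$. Hence $|F|\leq\ell$.

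Since $S$ is stable, a vertex of $S$ leaves $U$ only when it is added to $F$. Thus $S\subseteq F\cup C(S)$. Finally, each vertex chosen in step 1 lies in $S$ exactly when it lies in $F$. The procedure therefore runs identically on the inputs $S$ and $F$, and $C(S)=C(F)$.
\end{proof}

\begin{proof}[Proof (of Proposition \ref{prop:Pk})]
The hypotheses give $\ell\leq k/2$ and $2\mu\leq 1$. They also give $\ell\leq d\leq g^{d/2}\leq\mu N$.

Let $x_1,\dots,x_k$ be independent and uniform in $Q$. For $T\subseteq[k]$, write $F_T=\{x_j:j\in T\}$. If no two of the $x_i$ are adjacent, Claim \ref{cm:KW} provides a set $T$ with $|T|\leq\ell$ such that
\begin{equation}\label{eq:event}
x_i\in F_T\cup C(F_T)\qquad\text{for all } i\notin T.
\end{equation}
Fix such a $T$ and condition on $(x_j)_{j\in T}$. The set $F_T\cup C(F_T)$ is now determined, and it has at most $2\mu N$ elements. So (\ref{eq:event}) has probability at most $(2\mu)^{k-|T|}\leq(2\mu)^{k/2}$. There are at most $2^k$ choices of $T$, which gives $P_k(H)\leq(8\mu)^{k/2}$. Since $g\geq 8$ and $s\geq 600$, we have $8\mu\leq g^{1-s/300}\leq g^{-s/600}$.
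\end{proof}

The pieces are now in place for the main theorem.

\begin{proof}[Proof (of Theorem \ref{thm:main})]
Take
$$g=8,\qquad s=\left\lceil\frac{1200\log n}{\log 8}\right\rceil,\qquad k=\left\lceil s^2\log 8\right\rceil.$$
Then $s\geq 600$ and $8^{s/1200}\geq n$, so Proposition \ref{prop:Pk} gives $P_k(H(8,s))\leq n^{-k}$. By Proposition \ref{prop:feas} and Lemma \ref{lm:sample}, some graph $G$ on $n$ vertices has $\alpha(G)<k=O(\log^2 n)$ and has a $t$-representation with $t=8s=O(\log n)$.
\end{proof}

The same graphs work for the two stronger relaxations. The induction in the next proof is in the style of Feige and Krauthgamer \cite{FK03}, who analyzed the Lov\'asz--Schrijver relaxations on random graphs.

\begin{cor}\label{cor:stronger}
The integrality gap of $\vartheta'$ is $\Omega(n/\log^4 n)$. There is an absolute constant $C$ such that, for every $r\geq 1$ and $n\geq 3$, the integrality gap of $N_+^r(\FRAC(G))$ is at least $n/(C\log n)^{2r+2}$.
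\end{cor}

\begin{proof}
Let $G$ be the graph of Theorem \ref{thm:main}, and let $M$ be its $t$-representation, where $2\leq t=O(\log n)$. Write $tM=J+P$ with $P\succeq 0$, and let
$$W=(tM)\circ(tM)=J+2P+P\circ P.$$
Then $W-J\succeq 0$, and $W$ vanishes on edges and has diagonal entries $t^2$. All entries of $W$ lie in $[0,t^2]$, because $|M_{uv}|\leq 1$. The matrix $W/(nt^2)$ shows that $\vartheta'(G)\geq n/t^2$, which proves the first statement.

For $p\in[0,1]^n$, let $S(p)=\{u:p_u=1\}$. Let $\mathcal C_r$ be the set of vectors $p\in[0,1]^n$ that vanish on every neighbor of a vertex of $S(p)$ and satisfy $p_u\leq t^{-2r}/2$ for all $u\notin S(p)$. We show by induction that $\mathcal C_r\subseteq N_+^r(\FRAC(G))$. Applying this to the constant vector with entries $t^{-2r}/2$ then proves the second statement.

The case $r=0$ is immediate. Let $r\geq 1$ and $p\in\mathcal C_r$. Obtain $q$ from $p$ by setting the entries in $S(p)$ to zero, and let $\Delta$ be the diagonal matrix with $\Delta_{uu}=q_u-t^2q_u^2\geq 0$. Define
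$$Y=\begin{pmatrix}1\\p\end{pmatrix}\begin{pmatrix}1\\p\end{pmatrix}^T+\begin{pmatrix}0&0\\0&\Diag(q)(W-J)\Diag(q)+\Delta\end{pmatrix}.$$
Then $Y\succeq 0$ and $Ye_0=(1,p)$, and $Y_{uu}=p_u^2-q_u^2+q_u=p_u$ for $u\in[n]$.

If $p_u\in\{0,1\}$, then one of $Ye_u$ and $Y(e_0-e_u)$ is zero and the other is $(1,p)$, where $p\in\mathcal C_r\subseteq\mathcal C_{r-1}$. Otherwise write $Ye_u=p_u(1,p')$ and $Y(e_0-e_u)=(1-p_u)(1,p'')$. Both $p'$ and $p''$ equal $1$ on $S(p)$, while $p'_u=1$ and $p''_u=0$. For every other vertex $v$,
$$p'_v=p_vW_{uv},\qquad p''_v=p_v\,\frac{1-p_uW_{uv}}{1-p_u}.$$
Since $p_uW_{uv}\leq 1/2$ and $p_u\leq 1/2$, both values lie in $[0,t^2p_v]$. In particular, $p'$ and $p''$ vanish on the neighbors of $S(p)$. The vertex $u$ has no neighbor in $S(p)$ because $p_u>0$, and $W$ vanishes on edges, so $p'$ also vanishes on the neighbors of $u$. Hence $p',p''\in\mathcal C_{r-1}$, and the induction hypothesis finishes the proof.
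\end{proof}

\section{Graphs with Bounded Stability Number}\label{sec:bounded}

In Theorem \ref{thm:main} the stability number grows with $n$. We now keep it below a given $k$ and prove the following.

\begin{thm}\label{thm:bounded}
For all integers $k\geq 3$ and $n\geq 2$, there is a graph $G$ on $n$ vertices with $\alpha(G)<k$ and
$$\vartheta(G)\geq\frac1k\,n^{1-4800\sqrt{(\log k)/k}}.$$
\end{thm}

We make two changes to the construction. First, we take Kronecker powers, which enlarge the graph while leaving $k$ unchanged. Second, we let the number of groups $g$ grow with $s$. Keeping $g=8$ would give the weaker exponent $1-O((\log k)/\sqrt k)$.

\begin{prop}\label{prop:power}
Let $g\geq 8$, $s\geq 600$, $m\geq 1$, $k\geq s^2\log g$, and $1\leq n\leq g^{sm/1200}$ be integers. Then some graph $G$ on $n$ vertices has $\alpha(G)<k$ and has a $(gs)^m$-representation of rank at most $(gs)^{2m}$.
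\end{prop}

\begin{proof}
Let $H=H(g,s)$, and let $M$ be the representation from Proposition \ref{prop:feas}. Let $H^m$ be the graph on $Q^m$ in which two tuples are adjacent if they are adjacent in $H$ in at least one position.

The matrix $M^{\otimes m}$ has unit diagonal, vanishes on the edges of $H^m$, and has rank at most $(gs)^{2m}$. Write $gsM=J+P$ with $P\succeq 0$. Then
$$(gs)^mM^{\otimes m}-J^{\otimes m}=(J+P)^{\otimes m}-J^{\otimes m}$$
is a sum of Kronecker products of positive semidefinite matrices. Hence $M^{\otimes m}$ is a $(gs)^m$-representation of $H^m$.

A list of tuples contains no adjacent pair exactly when this holds in each of the $m$ positions. For uniformly random tuples the positions are independent, so Proposition \ref{prop:Pk} gives
$$P_k(H^m)=P_k(H)^m\leq g^{-smk/1200}\leq n^{-k}.$$
Now apply Lemma \ref{lm:sample}.
\end{proof}

For the rest of this section, let
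$$s=\left\lfloor\sqrt{k/\log k}\right\rfloor .$$
For $k\geq 3$ we have $s\geq\frac12\sqrt{k/\log k}$, $s^2\leq k$, and $s^2\log s\leq k$. So whenever $s\geq 600$, Proposition \ref{prop:power} applies with $g=s$.

\begin{proof}[Proof (of Theorem \ref{thm:bounded})]
If $s<600$, the exponent of $n$ in the theorem is negative, and the complete graph suffices. Otherwise take $g=s$ and $m=\lceil 1200\log n/(s\log s)\rceil$, so that $n\leq s^{sm/1200}$. Proposition \ref{prop:power} gives a graph with $\alpha(G)<k$ that has a $t$-representation for
$$t=s^{2m}\leq s^2n^{2400/s}\leq k\,n^{4800\sqrt{(\log k)/k}}.$$
Lemma \ref{lm:rep} completes the proof.
\end{proof}

The rank bound in Proposition \ref{prop:power} gives our result on nearly orthogonal vectors.

\begin{cor}\label{cor:orth}
Let $k\geq 3$ and $D\geq k^2$ be integers. There is a set of at least $D^{\sqrt{k/\log k}/38400}$ nonzero vectors in $\R^D$ such that any $k$ of them include an orthogonal pair.
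\end{cor}

\begin{proof}
It is enough to find $D^{s/19200}$ such vectors. If $s\leq 19200$, an orthonormal basis suffices. Otherwise take
$$g=s,\qquad m=\left\lfloor\frac{\log D}{4\log s}\right\rfloor,\qquad n=\left\lfloor s^{sm/1200}\right\rfloor .$$
Since $D\geq k^2\geq s^4$, we have $m\geq 1$ and $D^{1/2}\leq s^{4m}\leq D$. Hence $n\geq\lfloor D^{s/9600}\rfloor\geq D^{s/19200}$.

The representation in Proposition \ref{prop:power} is positive semidefinite and has rank at most $s^{4m}\leq D$. It is therefore the Gram matrix of $n$ unit vectors in $\R^D$. Among any $k$ vertices two are adjacent, and their vectors are orthogonal. Multiplying the vectors by distinct positive scalars makes them distinct and preserves orthogonality.
\end{proof}

\section{Conclusions}\label{sec:conc}

Our construction gives graphs on which $\vartheta$ is nearly as far from $\alpha$ and $\chi$ as the sandwich inequality allows. In particular, its worst-case ratio does not beat those of the combinatorial algorithms in \cite{Fei04,Hal93} by more than a factor of $O((\log\log n)^2)$. Three questions remain.

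\begin{ques}
Where between $n/\log^3 n$ and $n/\log^2 n$ does the integrality gap of $\vartheta$ lie?
\end{ques}

The missing logarithm in our proof comes from the edge density of $H$, which has order $1/\log n$ and is not a constant.

\begin{ques}
For large fixed $k$, are there graphs with $\alpha(G)<k$ and $\vartheta(G)\geq n^{1-O(1/k)}$?
\end{ques}

By the bound of Alon and Kahale \cite{AK98}, this would be the correct form of the exponent.

\begin{ques}
Does every fixed level of the Lasserre hierarchy have integrality gap $n/(\log n)^{O(1)}$ for the stable set problem?
\end{ques}

Tulsiani \cite{Tul09} proved a gap of $n/2^{O(\sqrt{\log n\log\log n})}$ for this hierarchy, and our solutions do not extend to it. The question can also be asked for the copositive hierarchy that starts at $\vartheta'$, which Baek and Vargas \cite{BV26} recently showed to be exact at level $\alpha(G)-1$.

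\begin{thebibliography}{99}

\bibitem{Alo94} N.~Alon. Explicit Ramsey graphs and orthonormal labelings. \emph{Electronic Journal of Combinatorics}, 1:R12, 1994.

\bibitem{AK98} N.~Alon and N.~Kahale. Approximating the independence number via the $\vartheta$-function. \emph{Mathematical Programming}, 80:253--264, 1998.

\bibitem{AR05} N.~Alon and V.~R\"odl. Sharp bounds for some multicolor Ramsey numbers. \emph{Combinatorica}, 25:125--141, 2005.

\bibitem{AS99} N.~Alon and M.~Szegedy. Large sets of nearly orthogonal vectors. \emph{Graphs and Combinatorics}, 15:1--4, 1999.

\bibitem{BV26} J.~Baek and L.~F. Vargas. Sum-of-squares certificates for copositive matrices via recursive identities: The de Klerk--Pasechnik conjecture and Hoffman--Pereira matrices. arXiv:2609.01010, 2026.

\bibitem{BLS20} I.~Balla, S.~Letzter, and B.~Sudakov. Orthonormal representations of $H$-free graphs. \emph{Discrete \& Computational Geometry}, 64:654--670, 2020.

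\bibitem{BS92} P.~Berman and G.~Schnitger. On the complexity of approximating the independent set problem. \emph{Information and Computation}, 96:77--94, 1992.

\bibitem{Bon70} A.~Bonami. \'Etude des coefficients de Fourier des fonctions de $L^p(G)$. \emph{Annales de l'Institut Fourier}, 20:335--402, 1970.

\bibitem{Erd67} P.~Erd\H{o}s. Some remarks on chromatic graphs. \emph{Colloquium Mathematicum}, 16:253--256, 1967.

\bibitem{Fei97} U.~Feige. Randomized graph products, chromatic numbers, and the Lov\'asz $\vartheta$-function. \emph{Combinatorica}, 17:79--90, 1997.

\bibitem{Fei04} U.~Feige. Approximating maximum clique by removing subgraphs. \emph{SIAM Journal on Discrete Mathematics}, 18:219--225, 2004.

\bibitem{FK03} U.~Feige and R.~Krauthgamer. The probable value of the Lov\'asz--Schrijver relaxations for maximum independent set. \emph{SIAM Journal on Computing}, 32:345--370, 2003.

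\bibitem{FLS04} U.~Feige, M.~Langberg, and G.~Schechtman. Graphs with tiny vector chromatic numbers and huge chromatic numbers. \emph{SIAM Journal on Computing}, 33:1338--1368, 2004.

\bibitem{FR87} P.~Frankl and V.~R\"odl. Forbidden intersections. \emph{Transactions of the American Mathematical Society}, 300:259--286, 1987.

\bibitem{GW19} S.~C. Gutekunst and D.~P. Williamson. Semidefinite programming relaxations of the traveling salesman problem and their integrality gaps. arXiv:1907.09054, 2019.

\bibitem{Hal93} M.~M. Halld\'orsson. A still better performance guarantee for approximate graph coloring. \emph{Information Processing Letters}, 45:19--23, 1993.

\bibitem{HMMW24} I.~Haviv, S.~Mattheus, A.~Milojevi\'c, and Y.~Wigderson. Larger nearly orthogonal sets over finite fields. Preprint, 2024.

\bibitem{Juh82} F.~Juh\'asz. The asymptotic behaviour of Lov\'asz' $\vartheta$ function for random graphs. \emph{Combinatorica}, 2:153--155, 1982.

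\bibitem{KMS98} D.~Karger, R.~Motwani, and M.~Sudan. Approximate graph coloring by semidefinite programming. \emph{Journal of the ACM}, 45:246--265, 1998.

\bibitem{KR11} B.~Klartag and O.~Regev. Quantum one-way communication can be exponentially stronger than classical communication. In \emph{Proceedings of STOC}, pages 31--40, 2011.

\bibitem{KW82} D.~J. Kleitman and K.~J. Winston. On the number of graphs without 4-cycles. \emph{Discrete Mathematics}, 41:167--172, 1982.

\bibitem{Lov79} L.~Lov\'asz. On the Shannon capacity of a graph. \emph{IEEE Transactions on Information Theory}, 25:1--7, 1979.

\bibitem{LS91} L.~Lov\'asz and A.~Schrijver. Cones of matrices and set-functions and 0--1 optimization. \emph{SIAM Journal on Optimization}, 1:166--190, 1991.

\bibitem{Sch79} A.~Schrijver. A comparison of the Delsarte and Lov\'asz bounds. \emph{IEEE Transactions on Information Theory}, 25:425--429, 1979.

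\bibitem{Tul09} M.~Tulsiani. CSP gaps and reductions in the Lasserre hierarchy. In \emph{Proceedings of STOC}, pages 303--312, 2009.

\bibitem{Wol07} P.~Wolff. Hypercontractivity of simple random variables. \emph{Studia Mathematica}, 180:219--236, 2007.

\end{thebibliography}

\appendix
\section{Proofs of the Hypercontractive and Binomial Estimates}

\begin{lm*}[Lemma \ref{lm:hyper}]
Let $g\geq 8$, let $U\subseteq Q$ be nonempty, and let $0\leq r\leq 1$. Then
$$\sum_{j=0}^d r^jw_j(U)\leq \left(\frac{N}{|U|}\right)^{2gr/\log g}.$$
\end{lm*}

\begin{proof}
Let $\eta=2gr/\log g$. If $\eta\geq 1$, the bound follows from $\sum_jw_j(U)=N/|U|$. So assume $\eta<1$, and let $p=2/(2-\eta)\in[1,2)$. Then $2(p-1)/p=\eta$. Expectations and norms below refer to uniform probability measures. Let $T=\Pi_0+\sqrt r\,\Pi_1$, which has nonnegative entries. We first show that
\begin{equation}\label{eq:hc}
\|T^{\otimes d}f\|_2\leq\|f\|_p\qquad\text{for every } f:[g]^d\to\R_{\geq 0}.
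\end{equation}

Suppose that $d=1$. By scaling we may assume $\E f=1$, so that $0\leq f\leq g$. For $0\leq u\leq g$, with $0\log 0=0$, Taylor's formula gives
$$u\log u-u+1=(u-1)^2\int_0^1\frac{1-v}{1+v(u-1)}\,dv.$$
The integral is nonincreasing in $u$. At $u=g$ it equals
$$\frac{g\log g-g+1}{(g-1)^2}\geq\frac{\log g-1}{g}\geq\frac{\log g}{2g},$$
because $\log g\geq 2$. Writing $\Ent(f)=\E[f\log f]$, we obtain $\E(f-1)^2\leq(2g/\log g)\Ent(f)$. Therefore
$$\|Tf\|_2^2=1+r\,\E(f-1)^2\leq 1+\eta\Ent(f)\leq e^{\eta\Ent(f)}.$$
Jensen's inequality for the probability measure with density $f$ gives $\E f^p\geq e^{(p-1)\Ent(f)}$. Hence $\|f\|_p^2\geq e^{\eta\Ent(f)}$, and (\ref{eq:hc}) holds for $d=1$.

For $d>1$, write points as $(x,y)\in[g]\times[g]^{d-1}$, and let $F=(I_g\otimes T^{\otimes(d-1)})f\geq 0$. Apply the case $d=1$ in the variable $x$, then Minkowski's inequality (valid since $p\leq 2$), and then induction in the variable $y$:
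$$\|T^{\otimes d}f\|_2\leq\Big\|\,\|F\|_{L^p(x)}\Big\|_{L^2(y)}\leq\Big\|\,\|F\|_{L^2(y)}\Big\|_{L^p(x)}\leq\Big\|\,\|f\|_{L^p(y)}\Big\|_{L^p(x)}=\|f\|_p.$$
This proves (\ref{eq:hc}).

Finally, take $f=(N/|U|)\one_U$. Since $T$ is symmetric and $T^2=\Pi_0+r\Pi_1$, Equation (\ref{eq:kron}) gives $\|T^{\otimes d}f\|_2^2=\sum_jr^jw_j(U)$. On the other hand, $\|f\|_p^2=(N/|U|)^{2(p-1)/p}=(N/|U|)^\eta$.
\end{proof}

\begin{lm*}[Lemma \ref{lm:binom}]
Let $g\geq 8$ and $s\geq 2$ be integers. A binomial random variable with $gs^2$ trials and success probability $1/g$ equals $s^2-s$ with probability at least $1/(25s)$.
\end{lm*}

\begin{proof}
Let $b(j)$ be the probability of the value $j$. For $1\leq j\leq gs^2$,
$$\frac{b(j-1)}{b(j)}=\frac{(g-1)j}{gs^2-j+1}.$$
This ratio is at most $1$ exactly when $j\leq s^2$, so $b$ is largest at $s^2$. The mean is $s^2$ and the variance is at most $s^2$. By Chebyshev's inequality, the $4s-1$ integers at distance less than $2s$ from $s^2$ have total probability at least $3/4$. Hence $b(s^2)\geq 3/(16s)$.

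For each of the $s$ values of $j$ with $s^2-s<j\leq s^2$, the ratio above is at least
$$\frac{(g-1)(s^2-s)}{(g-1)s^2+s}=\frac{1-1/s}{1+1/((g-1)s)}\geq\left(1-\frac1s\right)e^{-1/(7s)}.$$
Since $(1-1/s)^s\geq 1/4$ for $s\geq 2$, we conclude that
$$b(s^2-s)\geq\frac{3}{16s}\cdot\frac14\,e^{-1/7}>\frac{1}{25s}.\qedhere$$
\end{proof}

\end{document}
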